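\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corA}{Corollary A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\na}{\mathrm{na}}
\newcommand{\Xdiv}{X^{\mathrm{div}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ret}{ret}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[K\"ahler degenerations with prescribed masses]{K\"ahler degenerations with prescribed masses and conservation of restricted volumes}
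\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Witt Nystr\"om proved that a compact K\"ahler manifold can be deformed to the normal bundle of a submanifold with an arbitrarily small loss of volume. We show that no volume has to be lost, and we extend the result to every K\"ahler degeneration over a disc. The volume of the general fibre can be divided among the components of the zero fibre in any prescribed way, by a form which is K\"ahler outside an analytic subset of that fibre. The degeneration need not be projective, isotrivial or compactifiable. The proof rests on a conservation law: for every $(1,1)$-class on the total space, the restricted volumes along the components of the zero fibre add up to the volume of the very general fibre. In particular, a class which is big on the very general fibre contains a K\"ahler current near each fibre. As a further application we solve the non-Archimedean Monge--Amp\`ere equation for big transcendental classes on K\"ahler degenerations.
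\end{abstract}

\maketitle

\section{Introduction}

\subsection{K\"ahler degenerations}

Let $(\X,\omega)$ be a K\"ahler manifold of dimension $n+1\ge2$, and let $\tau:\X\to\D$ be a proper surjective holomorphic map to the unit disc, with connected fibres $X_t$, which is a submersion over $\D^*$. We call this a \emph{K\"ahler degeneration}. The zero fibre $X_0=\sum_{i\in I}m_iZ_i$ may be non-reduced, and its components may be singular. For $t\neq0$ we have
$$\sum_i m_i\int_{Z_i}\omega^n=\int_{X_t}\omega^n.$$
Which values can the terms on the left take, if we may change $\omega$ near $X_0$ but must keep its class on the other fibres?

Witt Nystr\"om \cite{WN} studied this question for modifications of a product $X\times\mathbb P^1$. His main example is the blow-up of $Y\times\{0\}$, where $Y\subsetneq X$ is a connected submanifold. Its zero fibre is the disjoint union of the normal bundle $N_{Y|X}$ and the blow-up $X'$ of $X$ along $Y$. He showed that a K\"ahler form on a further modification can put all but an $\epsilon$ of the mass on a chosen component \cite[Thms.~A, A$'$]{WN}, and that a closed positive current can put all of it there \cite[Thms.~B, B$'$]{WN}.

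\subsection{Prescribing the masses}

Our first result answers the question for all degenerations, with exact masses and smooth forms.

\begin{thmA}
Let $(\X,\omega)$ be a K\"ahler degeneration, $U$ a neighbourhood of $X_0$, and $p_i\ge0$ numbers with $\sum_ip_i=\int_{X_t}\omega^n$. There are an analytic set $A\subseteq X_0$ and a smooth K\"ahler form $\Omega$ on $\X\setminus A$ such that $\Omega=\omega$ outside $U$, the form $\Omega-\omega$ is $dd^c$-exact on $\X\setminus X_0$, and
$$m_i\int_{Z_i\setminus A}\Omega^n=p_i\qquad\text{for all }i\in I.$$
If only one of the numbers, say $p_0$, is nonzero, one can take $A=\bigcup_{i\neq0}Z_i$.
\end{thmA}

The last choice of $A$ is the smallest possible, since a component which is not contained in $A$ has positive mass. In the setting of \cite{WN} we obtain the following.

\begin{corA}
Let $(X,\omega_X)$ be a compact K\"ahler manifold and $\X$ the blow-up of $X\times\mathbb P^1$ along $Y\times\{0\}$. There is an $S^1$-invariant K\"ahler form $\Omega$ on $\X\setminus X'$ with $\Omega_{|X_1}=\omega_X$ and
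$$\int_{N_{Y|X}}\Omega^n=\int_X\omega_X^n.$$
Moreover $(N_{Y|X},\Omega)$ is symplectomorphic to an open subset of full measure in $(X,\omega_X)$.
\end{corA}

\subsection{Conservation of restricted volumes}

Let $\theta$ be a smooth closed real $(1,1)$-form on $\X$, and $\beta$ its Bott--Chern class. A current $T=\theta+dd^cu$ defined near $X_0$ is a \emph{K\"ahler current} in $\beta$ if $T\ge\epsilon\omega$ for some $\epsilon>0$.

\begin{definition}
The \emph{restricted volume} $\vol_{\X|Z_i}(\beta)$ is the supremum of $\int_{Z_i\setminus A_T}T^n$ over all K\"ahler currents $T\in\beta$ with analytic singularities, each defined on some neighbourhood of $X_0$. Here $A_T$ is the polar set of $T$. If there is no such current, the restricted volume is zero.
\end{definition}

The volume $\vol(\beta_{|X_t})$ is defined in the same way, using currents on $X_t$ alone.

\begin{thmB}
For every K\"ahler degeneration and every class $\beta$, the function $t\mapsto\vol(\beta_{|X_t})$ on $\D^*$ has a minimum $V(\beta)$, which it takes outside a countable set, and
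\begin{equation}\label{cons}
\sum_im_i\vol_{\X|Z_i}(\beta)=V(\beta).
\end{equation}
\end{thmB}

No positivity is assumed of $\beta$, and nothing is assumed about the position of the $Z_i$. One consequence is that a class which is big on uncountably many fibres contains a K\"ahler current near $X_0$. For line bundles this follows from Grauert's direct image theorem, which does not apply to transcendental classes.

For the deformation to the normal bundle, \eqref{cons} is the local form of the key equality of \cite{WN}, from which the formula for the derivative of the volume \cite[Thm.~C]{WN} is deduced there.

\subsection{More general distributions of mass}\label{sec:intro-na}

A \emph{model} is a manifold $\Y$ obtained from $\X$ by finitely many blow-ups with smooth centres in the zero fibres. It is again a K\"ahler degeneration. The components $E$ of the zero fibres $Y_0=\sum m_EE$ of all models, identified under strict transform, form a set $\Xdiv$. A real divisor $D$ supported on $Y_0$ defines a \emph{model function}
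$$f_D(E):=\ord_E(D)/m_E,\qquad E\in\Xdiv.$$
The model functions with rational coefficients are stable under maxima. Hence there is a unique compact Hausdorff space $X^{\na}$, containing $\Xdiv$ as a dense subset, such that the model functions form a dense subspace of $C(X^{\na})$. For a projective degeneration this is the Berkovich space of the generic fibre. We call $\Y$ an \emph{SNC model} if $Y_0$ has simple normal crossing support and all intersections of its components are connected. The dual complex of $Y_0$ then embeds in $X^{\na}$.

For a $\theta$-psh function $u$ near $X_0$ put $u^{\na}(E):=-\nu_E(u)/m_E$, where $\nu_E$ is the generic Lelong number. If $V(\beta)>0$, the \emph{envelope} of $f\in C(X^{\na})$ is the function on $\Xdiv$ given by
$$P(f):=\sup\{u^{\na}+c:\ u\text{ is $\theta$-psh near }X_0,\ c\in\R,\ u^{\na}+c\le f\}.$$

\begin{thmC}
Assume that $V(\beta)>0$.
\begin{enumerate}
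\item The formula $\MA(P(f_D)):=\sum_{E\subseteq Y_0}m_E\vol_{\Y|E}(\beta+\{D\})\,\delta_E$ extends uniquely to a map from envelopes to positive measures of mass $V(\beta)$ on $X^{\na}$ which is weakly continuous under uniform convergence.
\item If $\mu$ is a positive measure of mass $V(\beta)$ on the dual complex of an SNC model, there is an envelope $\varphi$ with $\MA(\varphi)=\mu$. It is unique up to an additive constant.
\item If $\beta=[\omega]$, the envelopes are exactly the uniform limits of the functions $f_D$ for which $\beta+\{D\}$ is K\"ahler near $Y_0$. For these, $\MA(f_D)=\sum_Em_E((\beta+\{D\})^n\cdot E)\,\delta_E$.
\end{enumerate}
\end{thmC}

\subsection{On the proof of Theorem B}

Let $W(\beta)$ be the supremum of the masses which K\"ahler currents defined near $X_0$ put on nearby fibres. There are four steps. The first two show that the left side of \eqref{cons} equals $W(\beta)$, and the last two that $W(\beta)=V(\beta)$.

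\subsubsection*{Step 1: Measure control}
Following an idea of \cite{WN}, we take envelopes whose obstacles approximate $\delta\log|\tau|^2$, and find fibres on which the contact sets carry almost all the mass. The global volume formulas used in \cite{WN} are not available over a disc. We use the comparison principle instead.

\subsubsection*{Step 2: Passing to the zero fibre}
We let the slope $\delta$ tend to zero. The Schwarz lemma then shows that the limits of the envelopes on the $Z_i$ are at least as singular as one fixed current on the total space. This replaces the Laplacian estimates of \cite{WN}.

\subsubsection*{Step 3: Filling in a circle}
We prove a statement of Hartogs type: a class which is K\"ahler on the fibres over a circle around $0$ contains a K\"ahler current near $X_0$.

\subsubsection*{Step 4: Spreading out}
The relative Douady space allows us to put the singularities of currents on individual fibres into a family. This reduces the case of a fibrewise big class to Step 3.

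\subsection{On the proofs of Theorems A and C}

By Theorem B, the restricted volumes of $\beta+\sum a_im_i\{Z_i\}$ have constant weighted sum, and this forces them to be continuous in $a$. A Perron argument then finds a vector $a$ with the prescribed masses. For Theorem A we glue a sequence of almost optimal currents in this class. For Theorem C we approximate $\mu$ by finitely supported measures and use a uniform Lipschitz bound on the dual complex.

\subsection{Related work}

\subsubsection{Differentiability of the volume}
For line bundles, the derivative of the volume along a divisor was identified with the restricted volume in \cite{BFJ09,LM}. Witt Nystr\"om's transcendental version was extended to arbitrary divisors by Vu \cite{Vu}. Tosatti \cite{To} has recently proved the transcendental Morse inequality, and with it differentiability in all directions. These results give a conservation law for big classes when the total space is a compact K\"ahler manifold. A degeneration over a disc need not extend to a family over a compact curve, and our proofs do not use them.

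\subsubsection{Volumes in families}
Boucksom \cite{Bo02} proved that the volume is upper semicontinuous in smooth K\"ahler families, and Demailly--P\u aun \cite{DP} that the K\"ahler cone is invariant under very general deformations. Volumes of adjoint classes in families are studied by Hacon--Li--Rao \cite{HLR}, who also use the relative Douady space, and by Liu--Wan \cite{LW}. Step 3 adapts the method of Chiose \cite{Ch} and Popovici \cite{Po} to a manifold with boundary.

\subsubsection{The non-Archimedean Monge--Amp\`ere equation}
For ample line bundles, Theorem C is due to Boucksom--Favre--Jonsson \cite{BFJ15,BFJ16}, with an algebraicity hypothesis removed in \cite{BGJKM}. Uniqueness in that case is due to Yuan--Zhang \cite{YZ}. Reboulet--Wu \cite{RW} treat quasimonomial measures for big numerical classes.

The closest transcendental result is that of Mesquita-Piccione--Witt Nystr\"om \cite{MW}, who solve the equation for K\"ahler classes and equivariant models of $X\times\mathbb P^1$. They note that restricted volumes can be prescribed in that setting. They also treat measures of finite energy, which we do not consider. The formula in Theorem C(1) comes from \cite{Li,MW}. What is new in Theorem C is that the degeneration is arbitrary and the class is both transcendental and merely big.

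\section{Preliminaries}

We normalize $dd^c$ so that $dd^c\log|\tau|^2=[X_0]$, and write $\theta_u:=\theta+dd^cu$. Pull-backs are usually left out of the notation. We say that $u$ is \emph{less singular} than $v$ if $u\ge v-C$.

\subsection{Regularization}

A function $u$ has \emph{analytic singularities} if locally $u=c\log\sum|f_j|^2+O(1)$, where $c\in\mathbb Q_{>0}$ and the $f_j$ generate a global coherent ideal.

\begin{theorem}[Demailly \cite{De}]\label{reg}
Let $u$ be $\theta$-psh on a K\"ahler manifold, let $U$ be a relatively compact open subset, and let $\epsilon>0$. For large $m$ there is a $(\theta+\epsilon\omega)$-psh function $u_m\ge u$ on $U$, smooth outside its polar set, with analytic singularities given by $c=1/m$ and the multiplier ideal of $mu$.
\end{theorem}

The result is usually stated on compact manifolds. Its proof glues finitely many local approximations, so it applies to $U$. The definition of the multiplier ideal shows that $\nu_E(u_m)\to\nu_E(u)$ for every prime divisor $E$ on a modification.

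Thus a K\"ahler current can be \emph{regularized}, that is, replaced by a less singular K\"ahler current with analytic singularities in the same class. By first taking a maximum of potentials, we can do this for finitely many currents at once.

If $T$ is a K\"ahler current with analytic singularities and $q$ is a log resolution of its ideal, then
\begin{equation}\label{res}
q^*T=R+[G],
\end{equation}
where $G$ is an effective divisor and $R\ge\epsilon q^*\omega$ has locally bounded potentials. Let $F$ be an effective exceptional divisor with $-F$ relatively ample. For small $\epsilon'>0$ the class $\{R\}-\epsilon'\{F\}$ contains a K\"ahler current with bounded potentials, and hence, by Theorem \ref{reg}, a K\"ahler form. Here and below we pass to relatively compact subsets when necessary.

\subsection{Monge--Amp\`ere masses}

Let $Z$ be a compact irreducible subvariety of dimension $n$, and $u$ a $\theta$-psh function near $Z$. We write $\int_Z\theta_u^n$ for the total non-pluripolar Monge--Amp\`ere mass \cite{BEGZ} of $u$ on a K\"ahler resolution of $Z$. It is zero if $u_{|Z}\equiv-\infty$.

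\begin{theorem}[\cite{BEGZ,WN19}]\label{mono}
If $u,v$ are $\theta$-psh on a compact K\"ahler manifold $Z$ and $u$ is less singular than $v$, then $\int_Z\theta_u^n\ge\int_Z\theta_v^n$.
\end{theorem}

By regularization, $\vol_{\X|Z_i}(\beta)$ is therefore the supremum of $\int_{Z_i}T^n$ over \emph{all} K\"ahler currents $T\in\beta$ near $X_0$.

The masses of two currents with analytic singularities, neither singular along $Z_i$, are top intersection numbers of nef classes on a common resolution of $Z_i$. The Khovanskii--Teissier inequalities then give
\begin{equation}\label{KT}
\vol_{\X|Z_i}((1-s)\beta+s\beta')^{1/n}\ge(1-s)\vol_{\X|Z_i}(\beta)^{1/n}+s\vol_{\X|Z_i}(\beta')^{1/n}
\end{equation}
for $s\in[0,1]$, provided that both volumes on the right are positive.

We also use the comparison principle \cite{BT}. If $u,v$ are locally bounded and $\theta$-psh on a manifold of dimension $N$, and $\{u<v\}$ is relatively compact, then
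\begin{equation}\label{comp}
\int_{\{u<v\}}\theta_v^N\le\int_{\{u<v\}}\theta_u^N.
\end{equation}

\subsection{Envelopes}

\begin{theorem}[Di Nezza--Trapani \cite{DNT}]\label{DNT}
Let $u$ be $\theta$-psh on a compact K\"ahler manifold of dimension $N$, and let $g\ge u$ be smooth. Then $\mathbf 1_{\{u=g\}}\theta_u^N=\mathbf 1_{\{u=g\}}\theta_g^N$.
\end{theorem}

Note that $\theta_g\ge0$ on the contact set $\{u=g\}$. For locally bounded $u$ the theorem holds on any complex manifold, because a germ of a bounded psh function extends to a quasi-psh function on $\mathbb P^N$. If $u$ is the largest $\theta$-psh function below $g$, then $\theta_u^N$ vanishes on $\{u<g\}$ by balayage \cite{BT}. So wherever this envelope is locally bounded,
\begin{equation}\label{env}
\theta_u^N=\mathbf 1_{\{u=g\}}\theta_g^N.
\end{equation}

\section{Step 1: Measure control}

Let $T\in\beta$ be a K\"ahler current with analytic singularities near $X_0$, and let $q:\Y\to\X$ be as in \eqref{res}. For small $t\neq0$ the fibre $Y_t$ is a smooth modification of $X_t$ which is not contained in $G$. Hence
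$$W(T):=\int_{X_t}T^n=\{R\}^n\cdot Y_t$$
does not depend on $t$. Let $W(\beta)$ be the supremum of these numbers, or zero if there is no such $T$.

We also have $W(T)=\{R\}^n\cdot Y_0$. Every component of $Y_0$ makes a nonnegative contribution, and the strict transform of $Z_i$ contributes at least $m_i\int_{Z_i}T^n$. Since one current can be chosen to serve all the $Z_i$, we get
\begin{equation}\label{easy}
\sum_im_i\vol_{\X|Z_i}(\beta)\le W(\beta).
\end{equation}
The next proposition prepares for the opposite inequality.

\begin{proposition}\label{control}
Given $T$ as above, there are $\theta$-psh functions $u,v_1,v_2,\dots$ on a fixed neighbourhood of $X_0$, points $t_k\to0$ in $\D^*$, and compact sets $K_k\subseteq X_{t_k}$ such that
\begin{enumerate}
\item $u$ is less singular than each $v_k$;
\item $v_k\le\frac1k\left(1+\log^+|\tau/t_k|^2\right)$;
\item $v_k\ge0$ on $K_k$, and $\int_{K_k}\theta^n\ge W(T)-1/k$.
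\end{enumerate}
\end{proposition}

\begin{proof}
Write $T=\theta_\psi$ and let $A$ be its polar set. After shrinking the disc and rescaling $\tau$, we may assume that all data are defined over a neighbourhood of $\overline\D$, that $\psi\le0$, and that $\int_{X_t}T^n=W(T)$ for all $t\in\D^*$.

Choose a smooth convex function $\chi$ with $\chi(x)=0$ for $x\le-2$, $\chi(x)=x+1$ for $x\ge0$, and $\chi(x)>x+1$ for $x<0$. For $0<r<1$ let
$$\rho_r:=\chi(\log|\tau/r|^2)+\log r^2-1,\qquad\sigma_r:=dd^c\rho_r.$$
Then $\rho_r\ge\log|\tau|^2$, with equality exactly where $|\tau|\ge r$, and $\rho_r$ decreases to $\log|\tau|^2$ as $r\downarrow0$. On the disc, $\sigma_r$ is a smooth probability measure supported in $\{r/e\le|\tau|\le r\}$.

Fix $\delta>0$. Let $u$ and $u_r$ be the largest $\theta$-psh functions on $\X$ below $0$ and $\delta\rho_r$ respectively. We have $\psi\le u$ and $u+\delta\rho_r\le u_r\le u$. The function $\lim_{r\to0}u_r-\delta\log|\tau|^2$ is nonpositive, so it extends across $X_0$ as a competitor for $u$. Therefore
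\begin{equation}\label{limit}
u_r\downarrow u+\delta\log|\tau|^2\qquad\text{as }r\downarrow0.
\end{equation}
Let $D_r$ be the closed set $\{u_r=\delta\rho_r\}$. By \eqref{env}, on $\X\setminus A$ we have
\begin{equation}\label{contact}
\theta_{u_r}^{n+1}=\mathbf 1_{D_r}\left(\theta^{n+1}+(n+1)\delta\,\theta^n\wedge\sigma_r\right).
\end{equation}

Since $T$ is a K\"ahler current, $(1+\kappa)\psi$ is $\theta$-psh for some $\kappa>0$. For $r<s<1$ and $0<\lambda<1$ put
$$w_\lambda:=(1-\lambda)u+\lambda(1+\kappa)\psi+\delta\rho_s,\qquad U_{r,\lambda}:=\{u_r<w_\lambda\}.$$
Outside $A$ we have $w_\lambda-u_r\le\lambda\kappa\psi+\delta(\rho_s-\rho_r)$. The last term is bounded and vanishes for $|\tau|\ge s$. So $U_{r,\lambda}$ lies in $\{|\tau|<s\}$ and is relatively compact in $\X\setminus A$. Now \eqref{comp} gives
$$\int_{\{|\tau|<s\}\setminus A}\theta_{u_r}^{n+1}\ge\int_{U_{r,\lambda}}\theta_{w_\lambda}^{n+1}\ge(n+1)\delta(1-\lambda)^n\int_{U_{r,\lambda}}\theta_u^n\wedge\sigma_s.$$
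By \eqref{limit}, the sets $U_{r,\lambda}$ increase to $\{|\tau|<s\}\setminus A$ as $r,\lambda\downarrow0$. Slicing and Theorem \ref{mono} show that
$$\int_{\{|\tau|<s\}\setminus A}\theta_u^n\wedge\sigma_s=\int_\D\Big(\int_{X_t}\theta_u^n\Big)\sigma_s(t)\ge W(T).$$
We insert \eqref{contact}, let $r\to0$ and $\lambda\to0$, and finally let $s\to0$. The contribution of the smooth form $\theta^{n+1}$ disappears, and we obtain
$$\liminf_{r\to0}\int_\D\Big(\int_{D_r\cap X_t}\theta^n\Big)\sigma_r(t)\ge W(T).$$

For $\delta=1/k$ we can thus choose $r<1/k$ and $0<|t_k|\le r$ such that $K_k:=D_r\cap X_{t_k}$ satisfies the integral bound in (3). The function $v_k:=u_r-\delta(\log r^2-1)$ is at most $\delta\chi(\log|\tau/r|^2)$, with equality on $K_k$. Since $0\le\chi(x)\le1+\max(x,0)$, it has the required properties.
\end{proof}

\section{Step 2: Passing to the zero fibre}

\begin{theorem}\label{key}
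We have $\sum_im_i\vol_{\X|Z_i}(\beta)=W(\beta)$.
\end{theorem}

\begin{proof}
We will show that, for $T$ as in Step 1 and every $\epsilon>0$,
\begin{equation}\label{hard}
W(T)\le\sum_im_i\vol_{\X|Z_i}(\beta+\epsilon[\omega]).
\end{equation}
This suffices. Indeed, for small $\epsilon$ we may apply \eqref{hard} to $T-\epsilon\omega$ in the class $\beta-\epsilon[\omega]$. As $W(T-\epsilon\omega)\to W(T)$, we get the reverse of \eqref{easy}.

Let $u,v_k,t_k,K_k$ be given by Proposition \ref{control}. By Theorem \ref{reg} there is $\tilde u\ge u$ near $X_0$, with analytic singularities, such that $\tilde T:=\theta+\epsilon\omega+dd^c\tilde u$ is a K\"ahler current. Write $q^*\tilde T=R+[G]$ on a resolution for which $G$, the zero fibre and the exceptional locus together form a divisor with simple normal crossing support. Let $\tilde Z_i$ be the strict transform of $Z_i$, and $Z_i^\circ\subseteq\tilde Z_i$ the complement of the other components of this divisor. We regard $Z_i^\circ$ as a Zariski open subset of $Z_i$, and define
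$$U_i(z):=\limsup_{k\to\infty,\ X_{t_k}\ni y\to z}v_k(y),\qquad z\in Z_i^\circ.$$
By property (2), $U_i\le0$. Near a point of $Z_i^\circ$ there are coordinates $(w,x)$ with $\tau=w^{m_i}$, and $X_{t_k}$ consists of $m_i$ sheets $\{w=\mathrm{const}\}$. After adding a local potential of $\theta$, the restrictions of the $v_k$ to these sheets are psh functions of $x$, uniformly bounded above. Hence $U_i$ is $\theta$-psh on $Z_i^\circ$ or identically $-\infty$.

We first claim that
\begin{equation}\label{usc}
W(T)\le\sum_im_i\int_{\{U_i=0\}}\theta^n.
\end{equation}
The positive parts $(\theta^n_{|X_t})_+$ converge weakly to $\sum m_i(\theta^n_{|Z_i^\circ})_+$ as $t\to0$. This is clear near the $Z_i^\circ$. No mass accumulates elsewhere, since these measures are bounded by $C\omega^n\wedge[X_t]$, which converges to $C\omega^n\wedge[X_0]$. Let $K\subseteq X_0$ be the set of limit points of the $K_k$. Each neighbourhood of $K$ contains $K_k$ for large $k$, so property (3) gives
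$$W(T)\le\sum_im_i\int_{K\cap Z_i^\circ}(\theta^n)_+.$$
It also gives $K\cap Z_i^\circ\subseteq\{U_i=0\}$. As $\theta_{|Z_i^\circ}\ge0$ on the latter set, \eqref{usc} follows.

Next we compare $U_i$ with $\tilde u$. Around a point of $\tilde Z_i$ choose coordinates $(w,x_1,\dots,x_n)$, defined near the closed unit polydisc, in which $\tilde Z_i=\{w=0\}$ and
$$\tau=(\text{unit})\cdot w^{m_i}\prod_jx_j^{b_j},\qquad G=\nu_0\{w=0\}+\sum_j\nu_j\{x_j=0\}.$$
For fixed $w\neq0$, property (2) bounds $v_k(w,\cdot)$ on the polydisc by $C+\frac1k\log^+|w^{m_i}/t_k|^2$. By property (1), the function $v_k(w,\cdot)-\sum_j\nu_j\log|x_j|^2$ is bounded above. It is therefore psh after adding a potential of $\theta$, and the maximum principle gives
$$v_k(w,x)\le\sum_j\nu_j\log|x_j|^2+C+\frac1k\log^+|w^{m_i}/t_k|^2,$$
with $C$ independent of $k$ and $w$. On $X_{t_k}$ the last term is at most $\frac1k(C-\sum_jb_j\log|x_j|^2)$. In the limit we get
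\begin{equation}\label{schwarz}
U_i(x)\le\sum_j\nu_j\log|x_j|^2+C.
\end{equation}

If $\nu_0>0$, we apply the same argument in the variable $w$, near a point of $Z_i^\circ$. It gives $v_k\le(\nu_0/m_i-1/k)\log|t_k|^2+C$ on $X_{t_k}$, so $U_i\equiv-\infty$.

Thus only indices with $\nu_0=0$ and $U_i\not\equiv-\infty$ contribute to \eqref{usc}. For these, \eqref{schwarz} says that $U_i$ extends to a $\theta$-psh function on $\tilde Z_i$, and that $\tilde u_{|\tilde Z_i}$ is less singular than $U_i$. Theorems \ref{DNT} and \ref{mono} give
$$\int_{\{U_i=0\}}\theta^n\le\int_{\{U_i=0\}}(\theta+\epsilon\omega)^n\le\int_{\tilde Z_i}(\theta+\epsilon\omega+dd^cU_i)^n\le\int_{Z_i}\tilde T^n.$$
Together with \eqref{usc} this proves \eqref{hard}.
\end{proof}

\section{Step 3: Filling in a circle}

We will use the solution of the Dirichlet problem \cite{GL,Bo12}. Let $(M,\eta)$ be a compact K\"ahler manifold of dimension $n+1$ with nonempty smooth boundary, and $dV$ a smooth positive volume form. Suppose that there is a smooth $\varphi$ with $\eta_\varphi>0$, $\varphi_{|\partial M}=0$ and $\eta_\varphi^{n+1}\ge dV$. Then there is such a $\varphi$ with $\eta_\varphi^{n+1}=dV$.

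\begin{theorem}\label{hartogs}
Suppose that $\beta_{|X_t}$ is K\"ahler for all $t$ on a circle $|t|=r_1$, where $0<r_1<1$. Then $\beta$ contains a K\"ahler current near $X_0$ with analytic singularities whose polar set lies in $X_0$.
\end{theorem}

\begin{proof}
A K\"ahler potential on one fibre extends to the nearby fibres. Using a partition of unity on the base, we can therefore choose $\theta$, $r_0<r_1$ and $b>0$ such that $\omega\le b\theta$ on $X_t$ for $r_0\le|t|\le r_1$.

Call $s\ge0$ \emph{good} if, over some disc of radius larger than $r_0$, the class $\beta+s[\omega]$ contains a K\"ahler current with analytic singularities whose polar set lies in finitely many fibres. Large $s$ are good. Put $c:=1/((n+1)b)$. We show that if $s$ is good, then so is every $s'\ge0$ with $s'>s-c$. After finitely many steps it follows that $0$ is good, which proves the theorem.

\emph{The boundary problem.} Resolve the singularities of a current for $s$. We get a K\"ahler form $\eta$ and an effective divisor $G$, supported in finitely many fibres, with $\eta+[G]\in\beta+s[\omega]$. Let $M$ be the part of the resolution over $|\tau|\le r$, where $r\in(r_0,r_1)$ is chosen so that $\partial M$ avoids these fibres.

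Near $\partial M$ we have $\eta=\theta+s\omega+dd^cf$ with $f$ smooth. Replace $\eta$ by $\eta-dd^c(\zeta f)+Ldd^c|\tau|^2$, where $\zeta(\tau)$ is a cut-off function equal to $1$ near $|\tau|=r$ and supported in a thin annulus. The new form is positive along the fibres over this annulus, hence K\"ahler for large $L$. It satisfies
\begin{equation}\label{bdry}
\omega\le b\eta\quad\text{on the fibres in }\partial M.
\end{equation}

A smooth function $\varphi$ which vanishes on $\partial M$ can be written $\varphi=h\log|\tau/r|^2$ near $\partial M$. Let $\oint$ denote the integral over $X_t$, averaged over $|t|=r$. Since $\eta_\varphi=\eta$ on these fibres, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_M(\eta_\varphi^j-\eta^j)\wedge\Theta=j\oint h\,\eta^{j-1}\wedge\Theta
\end{equation}
for closed forms $\Theta$ of complementary bidegree. In particular, for $N>0$ the set
$$\mathcal C:=\Big\{\varphi\in C^\infty(M):\ \eta_\varphi>0,\ \varphi_{|\partial M}=0,\ \int_M(\eta_\varphi^{n+1}-\eta^{n+1})=N\Big\}$$
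is convex.

Every $\varphi\in\mathcal C$ lies below the solution of $\eta_{\varphi_1}\wedge\eta^n=0$ with zero boundary values. Hence $h\ge-C_1$ on $\partial M$, with $C_1$ independent of $\varphi$ and $N$. By \eqref{bdry} and \eqref{stokes},
$$\int_M\eta_\varphi^n\wedge\omega\le\int_M\eta^n\wedge\omega+nb\oint(h+C_1)\eta^n=C_2+\frac{nbN}{n+1}.$$
We fix $N$ so large that the right side is at most $bN$. By \eqref{stokes} with $j=1$, the Laplacians of the functions in $\mathcal C$ have bounded mass. Green's formula then bounds $\mathcal C$ in $L^1$. So its closure $\overline{\mathcal C}$ in $L^1_{\mathrm{loc}}$ is a compact convex set of $\eta$-psh functions on the interior of $M$.

\emph{A lower bound.} Let $M^\circ$ be the interior of $M$ with the zero fibre and the finitely many modified fibres removed. Let $\Gamma$ be a smooth semipositive $(n,n)$-form with compact support in $M^\circ$ and $\int\omega\wedge\Gamma=1$. As $d\tau\neq0$ on $M^\circ$, a large multiple of $|\tau|^2-r^2$ is a subsolution of
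$$\eta_\varphi^{n+1}=\eta^{n+1}+N\omega\wedge\Gamma,\qquad\varphi_{|\partial M}=0.$$
So this problem has a solution $\varphi\in\mathcal C$. The inequality $\omega\le(\operatorname{tr}_{\eta_\varphi}\omega)\,\eta_\varphi$ gives, for the densities of the forms involved,
$$N(\omega\wedge\Gamma)^2\le(n+1)(\eta_\varphi^n\wedge\omega)(\eta_\varphi\wedge\Gamma).$$
By Cauchy--Schwarz, $N\le(n+1)bN\int\eta_\varphi\wedge\Gamma$. In other words,
\begin{equation}\label{test}
\int(\eta_\varphi-c\omega)\wedge\Gamma\ge0.
\end{equation}

In fact one $\varphi\in\overline{\mathcal C}$ satisfies \eqref{test} for all $\Gamma$. Otherwise, by compactness, finitely many forms $\Gamma_1,\dots,\Gamma_l$ would define an affine map from $\overline{\mathcal C}$ to $\R^l$ whose image misses $\R^l_{\ge0}$. A separating hyperplane would give a convex combination of the $\Gamma_j$ for which \eqref{test} fails on all of $\mathcal C$, a contradiction. For this $\varphi$ we have $\eta_\varphi\ge c\omega$ on $M^\circ$. The same holds on the whole interior of $M$, since $\eta_\varphi\ge0$ and the removed fibres have measure zero.

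\emph{The poles.} Choose $\varphi_k\in\mathcal C$ converging to $\varphi$, and consider the fibrewise energies
$$e_k(t):=\sum_{j=0}^n\int_{X_t}\varphi_k\,\eta_{\varphi_k}^j\wedge\eta^{n-j}.$$
They vanish on $|t|=r$, and $dd^ce_k=\tau_*(\eta_{\varphi_k}^{n+1}-\eta^{n+1})$ has bounded mass. So the $e_k$ are bounded in $L^1$. After passing to a subsequence, for almost every $t$ we have $\varphi_k\to\varphi$ in $L^1(X_t)$ and, by Fatou's lemma, $\liminf|e_k(t)|<\infty$. The energy is upper semicontinuous, so $\varphi_{|X_t}$ has finite energy. It therefore has zero Lelong numbers \cite{GZ}, and so does $\varphi$ at every point of $X_t$.

The push-forward $S$ of $\eta_\varphi+[G]$ lies in $\beta+s[\omega]$ and dominates $c\omega$. Regularize the K\"ahler current $S-(s-s')\omega$ over a slightly smaller disc. The polar set of the result is analytic and misses almost every fibre, so its image in the disc is discrete. Hence $s'$ is good.
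\end{proof}

\section{Step 4: Spreading out}

We need two facts. By Fujiki \cite{Fu79,Fu84}, over a disc $Q\Subset\D$ the relative Douady space of $\X\to\D$ has countably many irreducible components, each proper over $Q$. By Demailly--P\u aun \cite[Thm.~0.9]{DP}, in a smooth family of compact K\"ahler manifolds over a connected manifold, a $(1,1)$-class on the total space which is K\"ahler on one fibre is K\"ahler on all fibres outside a countable union of proper analytic subsets of the base.

For $b\in\D$, define $W_b(\beta)$ like $W(\beta)$, using K\"ahler currents near $X_b$.

\begin{proposition}\label{spread}
Let $L\ge0$. If $\vol(\beta_{|X_t})>L$ for uncountably many $t\in\D^*$, then $W_b(\beta)>L$ for every $b\in\D$.
\end{proposition}

\begin{proof}
For each such $t$ choose a K\"ahler current in $\beta_{|X_t}$ of mass larger than $L$, with analytic singularities given by $c_t\in\mathbb Q$ and an ideal $\mathfrak a_t$. Keeping uncountably many $t$, we may assume that $c_t=c$ is constant and that all $t$, as well as $b$, lie in a disc $Q\Subset\D$.

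Among the irreducible closed analytic subsets of the relative Douady space which contain uncountably many of the points $[\mathfrak a_t]$, choose one, $H$, of minimal dimension. It is proper and surjective over $Q$. A proper closed analytic subset of $H$ contains only countably many $[\mathfrak a_t]$. These properties persist when we replace $H$ by a resolution.

Let $\X_H$ be the component of $\X\times_\D H$ which dominates $H$. Take a log resolution $q:\Y\to\X_H$ of the universal ideal, which then becomes $\mathcal O(-G)$. There is a dense Zariski open set $H^\circ\subseteq H$, lying over $Q\setminus\{0,b\}$, over which $\Y\to H$ is a submersion, each fibre $Y_h$ is a modification of the corresponding $X_t$, and no $Y_h$ lies in $G$ or in the exceptional locus. Choose $h_1\in H^\circ$ corresponding to some $\mathfrak a_t$, and $h_0\in H$ over $b$. Replace $H$ by a connected relatively compact open set containing both points.

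Let $F$ be an effective exceptional divisor with $-F$ relatively ample. By the discussion after \eqref{res}, for small $\epsilon>0$ the class
$$\alpha:=\beta-\{cG+\epsilon F\}$$
is K\"ahler on $Y_{h_1}$, and $\alpha^n\cdot Y_{h_1}>L$. Hence it is K\"ahler on $Y_h$ for very general $h\in H^\circ$.

In a coordinate ball around $h_0$, let $\gamma$ be the disc cut out by the line through $h_0$ and a very general point. All but countably many $h\in\gamma$ lie in $H^\circ$ and have $\alpha_{|Y_h}$ K\"ahler. Shrink $\gamma$ so that $\gamma\setminus\{h_0\}\subseteq H^\circ$ and $\gamma$ is a finite branched cover of a disc around $b$. Let $\mathcal W\to\gamma$ be a resolution of the closure of the part of $\Y$ over $\gamma\setminus\{h_0\}$, unchanged away from $h_0$. Near $X_b$ the map $g:\mathcal W\to\X$ is projective, surjective and generically finite. After shrinking, $\mathcal W$ is therefore a K\"ahler degeneration.

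There are arbitrarily small circles around $h_0$ over which $\alpha$ is fibrewise K\"ahler. By Theorem \ref{hartogs}, $\alpha$ contains a K\"ahler current $S$ near the central fibre of $\mathcal W$, with bounded potentials on the other fibres. Write $S+[cG+\epsilon F]=g^*\theta+dd^cw$. This current dominates $\epsilon'g^*\omega$ for some $\epsilon'>0$.

Where $g$ is a finite covering, put $u(x):=\max_{g(y)=x}w(y)$. This function is $(\theta-\epsilon'\omega)$-psh and locally bounded above, so it extends to a neighbourhood of $X_b$. Regularizing, we get a K\"ahler current $T\in\beta$ whose potential pulls back to a function $\ge w$. By Theorem \ref{mono}, its mass on the nearby fibres is at least $\int_{Y_h}S^n=\alpha^n\cdot Y_h>L$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Proposition \ref{spread} with $L=W_b(\beta)$ shows that $\vol(\beta_{|X_t})\le W_b(\beta)$ outside a countable set. On the other hand, the mass on nearby fibres of a K\"ahler current defined near $X_{b'}$ is a lower bound for $\vol(\beta_{|X_t})$ on a punctured neighbourhood of $b'$. Hence $W_{b'}(\beta)\le W_b(\beta)$ for all $b,b'$, and so $W_b(\beta)=W(\beta)$ for all $b$.

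Theorem \ref{key}, applied around a point $t\neq0$, gives
$$W(\beta)=\vol_{\X|X_t}(\beta)\le\vol(\beta_{|X_t}).$$
Thus $W(\beta)$ is the minimum of the volumes, and it is attained outside a countable set. Theorem \ref{key} at $0$ is now \eqref{cons}.
\end{proof}

\section{K\"ahler forms with prescribed masses}

Assume that $V:=V(\beta)>0$. For $a\in\R^I$ put
$$\beta_a:=\beta+\sum_ja_jm_j\{Z_j\},\qquad M_i(a):=m_i\vol_{\X|Z_i}(\beta_a).$$
By Theorem B we have $\sum_iM_i(a)=V$ for all $a$.

A K\"ahler current remains one after a small smooth perturbation, and its mass changes continuously. So each $M_i$ is lower semicontinuous. As their sum is constant, \emph{the $M_i$ are continuous}. Adding a multiple of $[Z_j]$ with $j\neq i$ does not change the mass of a current on $Z_i$, and therefore
\begin{equation}\label{monot}
a\le a'\ \text{ and }\ a_i=a_i'\quad\Longrightarrow\quad M_i(a)\le M_i(a').
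\end{equation}

The next lemma is a variant of an estimate used in \cite{BFJ16} and in the last section of \cite{WN}.

\begin{lemma}\label{osc}
There is a constant $C$ such that, for every $a$ and every closed positive current $T\in\beta_a$ near $X_0$, the numbers $s_j:=a_j-\nu_{Z_j}(T)/m_j$ satisfy $\max s-\min s\le C$. In particular $M_i(a)>0$ implies $a_i\le\min a+C$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{reg} to $T-\sum\nu_{Z_j}(T)[Z_j]$. We get a positive current in $\beta_s+[\omega]$ whose polar set contains no $Z_j$. Hence $(\beta_s+[\omega])\cdot[\omega]^{n-1}\cdot Z_j\ge0$. Since $\{X_0\}=0$, this gives
$$\sum_{l\neq j}(s_l-s_j)\,m_l\left([\omega]^{n-1}\cdot Z_l\cdot Z_j\right)\ge-C',$$
with $C'$ independent of $a$ and $T$. The intersection numbers are nonnegative, and positive when $Z_l$ meets $Z_j$. So a bound on $\max s-s_j$ implies a bound on $\max s-s_l$ for every such $l$. The first claim follows because $X_0$ is connected. If $M_i(a)>0$ we can choose $T$ with $s_i=a_i$, while $s\le a$. This gives the second claim.
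\end{proof}

\begin{proposition}\label{mink}
If $p_i\ge0$ and $\sum p_i=V$, there is $a\in\R^I$ with $M_i(a)=p_i$ for all $i$.
\end{proposition}

\begin{proof}
We use the Perron method, as for the discrete real Monge--Amp\`ere equation \cite{OP}. Choose an index $0$ with $p_0>0$, and consider the closed set
$$\mathcal S:=\{a:\ a_0=0\ \text{ and }\ M_i(a)\le p_i\ \text{ for all }i\neq0\}.$$
By Lemma \ref{osc} it contains the point with $a_i=C+1$ for all $i\neq0$. On $\mathcal S$ we have $M_0\ge p_0>0$, so $a_j\ge-C$ for all $j$. Thus $\sum a_j$ attains its minimum on $\mathcal S$ at some $a$.

Suppose that $M_i(a)<p_i$ for some $i\neq0$. By continuity and \eqref{monot}, we could decrease $a_i$ slightly without leaving $\mathcal S$. So $M_i(a)=p_i$ for all $i\neq0$, and then also for $i=0$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Take $\beta=[\omega]$ and $a$ as in Proposition \ref{mink}. Adding a constant to $a$ does not change $\beta_a$, so we may assume that $\min a=0$. If only $p_0$ is nonzero, we take $a_0=0$ and $a_i=C+1$ for $i\neq0$. In this proof let $\theta$ be a smooth form in $\beta_a$, and write
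$$\omega+\sum_ia_im_i[Z_i]=\theta+dd^c\psi_0\quad\text{on }\X.$$

By regularization there are potentials $\psi_1,\psi_2,\dots$ of K\"ahler currents in $\beta_a$ near $X_0$, with analytic singularities and smooth outside their polar sets, such that $\psi_k$ is less singular than $\psi_{k-1}$ and $m_i\int_{Z_i}\theta_{\psi_k}^n\to p_i$ for all $i$. We may assume that the polar set $A$ of $\psi_1$ contains no $Z_i$ with $p_i>0$. It lies in $\bigcup_{a_i>0}Z_i$ and contains the polar sets of all later $\psi_k$.

Choose a neighbourhood $U_1\Subset U$ of $X_0$, and neighbourhoods $U_2,U_3,\ldots\subseteq U_1$ of $A$ which shrink to $A$, such that $\psi_k$ is defined near $\overline{U_k}$. Put $\phi_0:=\psi_0$ and
$$\phi_k:=\widetilde{\max}(\phi_{k-1},\psi_k-C_k)\ \text{ on }U_k,\qquad\phi_k:=\phi_{k-1}\ \text{ outside }U_k.$$
Here $\widetilde{\max}$ is a regularized maximum which exceeds the maximum by at most $2^{-k}$. The constant $C_k$ is so large that $\psi_k\le C_k$ on $U_k$ and the two definitions agree near $\partial U_k$.

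For $k\ge1$ the form $\theta_{\phi_k}$ is smooth and K\"ahler outside $A$, and the sequence $\phi_k$ is locally stationary there. Its limit $\phi$ thus defines a K\"ahler form $\Omega:=\theta_\phi$ on $\X\setminus A$. We have $\Omega=\omega+dd^c(\phi-\psi_0)$ outside $X_0$, and $\phi=\psi_0$ outside $U$.

Since $\phi\le\max(\psi_0,0)+1$, it extends to a $\theta$-psh function on $\X$. This function is less singular than every $\psi_k$, so Theorem \ref{mono} gives $m_i\int_{Z_i\setminus A}\Omega^n\ge p_i$. On the other hand $[X_t]\to[X_0]$, and so
$$\sum_im_i\int_{Z_i\setminus A}\Omega^n\le\liminf_{t\to0}\int_{X_t}\Omega^n=\sum_ip_i.$$
Hence equality holds for each $i$. In particular every $Z_i$ with $p_i=0$ lies in $A$, which gives the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary A]
Start from an $S^1$-invariant K\"ahler form on $\X$ which equals $\omega_X+\omega_{FS}$ for $|\tau|\ge1/2$. Run the preceding proof over $\D$, with $U=\{|\tau|<1/2\}$ and all the mass on the exceptional divisor. Then $A=X'$. We can take $\theta$ and $\psi_0$ invariant, and $\psi_{k+1}$ less singular than $\sup_{g\in S^1}\psi_k\circ g$. The average of $\phi$ over $S^1$ is then still less singular than every $\psi_k$. The end of the proof therefore applies to this average, and gives $\Omega$.

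On $\X\setminus X'$ the map $\tau$ is a submersion, and $\Omega$ defines a symplectic connection. Parallel transport along $[0,1]$ exists for a short time from each point of $N_{Y|X}$. It then continues up to time $1$, because the fibres over $(0,1]$ are compact. This gives a symplectic embedding of $N_{Y|X}$ in $X_1$, whose image has full volume.
\end{proof}

\section{The non-Archimedean Monge--Amp\`ere equation}

We keep the assumption $V=V(\beta)>0$. Functions of the form $u^{\na}+c$, as in Section \ref{sec:intro-na}, will be called \emph{competitors}.

Let $f=f_D$ be defined on a model $\Y$. The current $T=\theta_u+[D]-c[Y_0]$ is positive exactly when $u^{\na}+c\le f$ at the components of $Y_0$. Every closed positive current in $\beta+\{D\}$ near $Y_0$ arises in this way, and
\begin{equation}\label{dict}
u^{\na}(E)+c=f(E)-\nu_E(T)/m_E\qquad\text{for all }E\in\Xdiv.
\end{equation}
In particular, a competitor which is at most $f$ at the components of $Y_0$ is at most $f$ everywhere.

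\subsection{The operator}

For $f=f_D$ put
$$M(f):=\sum_{E\subseteq Y_0}m_E\vol_{\Y|E}(\beta+\{D\})\,\delta_E.$$
By Theorem B this measure has mass $V$.

It does not change when we pass to a higher model $q:\Y'\to\Y$. Indeed, K\"ahler currents push forward to K\"ahler currents. Conversely, the pull-back of a K\"ahler form $\eta$ on $\Y$ is cohomologous to $\eta'+[F]$, with $\eta'$ K\"ahler and $F$ effective and exceptional. So a K\"ahler current $T$ on $\Y$ gives K\"ahler currents $q^*(T-\epsilon\eta)+\epsilon(\eta'+[F])$ on $\Y'$. It follows that the restricted volumes along $E$ and its strict transform agree. As the total mass is $V$ on both models, the new components get no mass.

For model functions $f,g$ we have the comparison inequality
\begin{equation}\label{nacomp}
M(f)(\{f>g\})\le M(g)(\{f>g\}).
\end{equation}
To see this, take a common model, and let $h$ be the model function on it which equals $\min(f,g)$ at the components of the zero fibre. By \eqref{monot},
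$$V=M(h)(X^{\na})\le M(f)(\{f\le g\})+M(g)(\{f>g\}),$$
which is \eqref{nacomp}. Replacing $g$ by $g+s$ and integrating over $s\in\R$, we get
\begin{equation}\label{nacomp2}
\int\chi(f-g)\,M(f)\le\int\chi(f-g)\,M(g)
\end{equation}
for every continuous nondecreasing function $\chi$.

\begin{proof}[Proof of Theorem C(1)]
Fix a model function $h=f_H$. On its model choose a K\"ahler class $\gamma$, equal to $C[\omega]$ on the nonzero fibres, such that $\gamma+\{H\}$ is K\"ahler too. Let $f=f_D$ be defined on a higher model, and let $s>0$. The restricted volumes of $\beta+\{D\}+s(\gamma+\{H\})$ dominate those of both $\beta+\{D\}$ and $\beta+\{D+sH\}$. So by Theorem B, the total variation of $M(f+sh)-M(f)$ is at most
$$\epsilon(s):=2\big(V(\beta+sC[\omega])-V\big).$$
This does not depend on $f$. It tends to $0$ with $s$, by continuity of the volume on a fibre where $\vol(\beta_{|X_t})=V$. Now \eqref{nacomp2}, for the pair $f+sh,g$ and $\chi(x)=x$, gives
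\begin{equation}\label{equi}
\int h\,\big(M(f)-M(g)\big)\le\frac{2V}{s}\sup|f-g|+\epsilon(s)\sup|h|.
\end{equation}
Hence $M$ extends continuously to $C(X^{\na})$. The inequality \eqref{nacomp2}, and with it \eqref{nacomp}, passes to the limit.

For $f=f_D$ on $\Y$, let $\hat f=f_{\hat D}$ be the model function on $\Y$ which equals $P(f)$ at the components of $Y_0$. By \eqref{dict}, we can subtract $[D-\hat D]$ from every K\"ahler current in $\beta+\{D\}$ and still have a K\"ahler current. So $M(\hat f)\ge M(f)$, and equality holds because the total masses agree.

Since $\sup|\hat f-\hat g|\le\sup|P(f)-P(g)|$, the estimate \eqref{equi} remains true with $\sup|P(f)-P(g)|$ in place of $\sup|f-g|$. As $P$ is $1$-Lipschitz, this version extends to continuous $f,g$. Thus $\MA(P(f)):=M(f)$ is well defined and continuous. It is unique because model functions are dense.
\end{proof}

\begin{lemma}\label{dom}
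If $f,g\in C(X^{\na})$ and $g\le f$ almost everywhere for $M(f)$, then $P(g)\le P(f)$.
\end{lemma}

\begin{proof}
It suffices to show that $P(g)\le f$. Suppose that $P(g)(E)>f(E)+2\delta$ with $\delta>0$. Choose a model function $f_D$ with $g\le f_D\le g+\delta$, on a model containing $E$. By \eqref{dict} there is a positive current $T\in\beta+\{D\}$ with
$$f_D(E)-\nu_E(T)/m_E>f(E)+\delta.$$
By Theorem B this class contains a K\"ahler current. Taking a convex combination with it and regularizing, we may assume that $T$ is a K\"ahler current with analytic singularities.

Let $h$ be the model function of $D-\sum_{E'\subseteq Y_0}\nu_{E'}(T)E'$. Then $h\le g+\delta$ and $h(E)>f(E)+\delta$. Also $M(h)(\{E\})>0$, as the current $T-\sum\nu_{E'}(T)[E']$ shows. By \eqref{nacomp},
$$0<M(h)(\{h>f+\delta\})\le M(f)(\{h>f+\delta\})\le M(f)(\{g>f\})=0,$$
a contradiction.
\end{proof}

\subsection{A Lipschitz bound}

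Replacing $\X$ by a model, we assume that it is SNC. Put $Z_J:=\bigcap_{j\in J}Z_j$. The dual complex $\Delta$ is the union of the simplices $\{w\in\R_{\ge0}^J:\sum m_jw_j=1\}$ with $Z_J\neq\emptyset$.

We recall the standard description of $\Delta$ by monomial valuations; see \cite[\S3]{BFJ16}. Let $u$ have analytic singularities given by $c$ and an ideal $\mathfrak a$. In coordinates $(z,y)$ with $Z_j=\{z_j=0\}$ for $j\in J$, expand the local sections of $\mathfrak a$ as $f=\sum_df_d(y)z^d$. The Newton polyhedron
$$N_J:=\operatorname{conv}\{cd:\ f_d\not\equiv0\text{ for some }f\in\mathfrak a\}+\R_{\ge0}^J$$
does not depend on the chart, and it projects onto $N_{J'}$ for $J'\subseteq J$. The rational points $w\in\Delta$ belong to $\Xdiv$, and
$$u^{\na}(w)=-\min_{N_J}\langle w,\cdot\rangle.$$
The model functions $f_{Z_i}$ are the coordinates of a continuous retraction $\ret:X^{\na}\to\Delta$, and $u^{\na}\le u^{\na}\circ\ret$ on $\Xdiv$. By regularization, this last inequality holds for all competitors.

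For ample line bundles the following lemma is proved in \cite{BFJ16}.

\begin{lemma}\label{lip}
The competitors are uniformly Lipschitz on the rational points of $\Delta$.
\end{lemma}

\begin{proof}
By Theorem \ref{reg} it is enough to treat $(\theta+\omega)$-psh functions $u$ with analytic singularities. Subtracting a multiple of $\log|\tau|^2$, we may assume that $\min_i\nu_{Z_i}(u)=0$. We bound the vertices of the $N_J$ by induction on $|J|$. For $|J|=1$ the bound is Lemma \ref{osc}, applied to $\beta+[\omega]$.

Let $v$ be a vertex of $N_J$, where $|J|\ge2$. Fix $l\in J$ and put $J':=J\setminus\{l\}$. Choose a generic positive weight $(w',w_l)$ whose minimum on $N_J$ is attained at $v$. Then $w'$ attains its minimum on $N_{J'}$ at a single vertex $v'=cd$. If $(v',b)\in N_J$, comparing the weights of $v$ and $(v',b)$ gives $v_l\le b$. So we need to find such a $b$ which is bounded.

Let $s_j$ be defining sections of the $Z_j$, with smooth Hermitian metrics. In a chart along $Z_{J'}$, consider the regularized upper limit as $\lambda\to+\infty$ of
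$$\Big(u-\sum_{j\in J'}v'_j\log|s_j|^2\Big)\big((e^{-\lambda w'_j}z_j)_{j\in J'},\,y\big),\qquad z\in(\mathbb C^*)^{J'}.$$
It is psh up to a smooth function of $y$. For $f\in\mathfrak a$, the rescaled functions $e^{\lambda\langle w',d\rangle}f(e^{-\lambda w'}z,y)$ converge locally uniformly to $f_d(y)z^d$. So the limit equals $c\log\sum|f_d(y)|^2+O(1)$, where $f$ runs over generators of $\mathfrak a$. By Liouville's theorem it is independent of $z$. It is then also independent of the chart, being the upper limit of a global function along points where $|s_j|$ is comparable to $e^{-\lambda w'_j}$.

We obtain a closed positive current on the compact manifold $Z_{J'}$, in the class $\beta+[\omega]-\sum_{j\in J'}v'_j\{Z_j\}$. Its Lelong number along the hypersurface $Z_J$ is $b=c\min_f\ord_{Z_J}f_d$, and $(v',b)\in N_J$. By induction the class stays in a bounded set. Hence so does $b$.
\end{proof}

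\subsection{Solving the equation}

\begin{proof}[Proof of Theorem C(2)]
Choose measures $\mu_k$ of mass $V$, supported on finitely many rational points of $\Delta$, which converge weakly to $\mu$. By Proposition \ref{mink}, applied on a model containing these points, there are model functions $f_k'$ with $M(f_k')=\mu_k$. By Lemma \ref{lip}, the functions $P(f_k')$ define uniformly Lipschitz functions $\varphi_k$ on $\Delta$. After adding constants and passing to a subsequence, the $\varphi_k$ converge uniformly to some $\varphi_\infty$.

Take a model which contains $\supp\mu_k$ and carries a model function within $1/k$ of $\varphi_k\circ\ret$. Let $f_k$ be the model function on it which equals $\varphi_k\circ\ret$ at the components of the zero fibre. Then $f_k\to f:=\varphi_\infty\circ\ret$ uniformly.

A competitor below $f_k'$ lies below $\varphi_k\circ\ret$, and hence below $f_k$. Conversely, $f_k\le f_k'$ on $\supp\mu_k$, so $P(f_k)\le P(f_k')$ by Lemma \ref{dom}. Thus $P(f_k)=P(f_k')$ and $M(f_k)=\mu_k$. In the limit, $\MA(P(f))=M(f)=\mu$.

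For uniqueness we adapt an argument of Dinew \cite{Di}. Let $f'$ be continuous with $M(f')=\mu$, and suppose that $f-f'$ is not constant on $\supp\mu$. Choose numbers $a<a'$ strictly between its minimum and its maximum there. Choose a continuous function $g>0$ on $\Delta$ with $\int g\,d\mu=V$ and $g>1$ on $\{f-f'\ge a\}$.

Let $c_k\to1$ be the constants for which $c_kg\mu_k$ has mass $V$. Along a subsequence, the construction above gives model functions $h_k$ with $M(h_k)=c_kg\mu_k$ which converge uniformly to some $h$. Apply \eqref{KT} to $f_k$ and $h_k$, and pass to the limit. For $f_s:=(1-s)f+sh$ this gives
$$M(f_s)\ge(1-s+sg^{1/n})^n\mu.$$
For small $s>0$ the set $O:=\{f_s>f'+a'\}$ lies in $\{f-f'>a\}$ and has $\mu(O)>0$. Then $M(f_s)(O)>\mu(O)=M(f')(O)$, which contradicts \eqref{nacomp}.

So $f-f'$ is constant on $\supp\mu$. By Lemma \ref{dom}, applied in both directions, $P(f)-P(f')$ is constant.
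\end{proof}

\begin{proof}[Proof of Theorem C(3)]
If $\beta+\{D\}$ is K\"ahler near $Y_0$, then $P(f_D)=f_D$ by \eqref{dict}, and the restricted volumes are intersection numbers by Theorem \ref{mono}. A uniform limit $f$ of such functions also satisfies $P(f)=f$.

For the converse it suffices to approximate $P(f_D)$ for an arbitrary $D$. As in \cite{BFJ16}, we use multiplier ideals. Since $\beta=[\omega]$, the class $\beta+\{D\}$ contains the sum of a K\"ahler form on $\Y$ and an effective divisor supported on $Y_0$. Write this current as $\theta_D+dd^c\psi$, with $\theta_D$ smooth and $\psi\le0$ over a fixed smaller disc. Let $v_*$ be the largest nonpositive $\theta_D$-psh function over that disc.

If $v$ is $\theta_D$-psh near $Y_0$ and $C$ is large, then $\max(v-C,\psi)$ extends by $\psi$ to a nonpositive $\theta_D$-psh function over the whole disc. So $v_*$ is less singular than every such $v$, and \eqref{dict} gives $P(f_D)=f_D+v_*^{\na}$.

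Regularize $(1-\epsilon)v_*+\epsilon\psi$ to get a potential $v_\epsilon\ge\psi$ of a K\"ahler current with analytic singularities in $Y_0$. As $\psi^{\na}$ is bounded,
$$P(f_D)-C\epsilon\le f_D+v_\epsilon^{\na}\le P(f_D).$$
On a model which resolves $v_\epsilon$ as in \eqref{res}, we have $f_D+v_\epsilon^{\na}=f_{D-G}$. The class $\beta+\{D-G-\epsilon'F\}$ is K\"ahler near the zero fibre for all small $\epsilon'>0$, and this gives the required approximation.
\end{proof}

\end{document}
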